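# A Rokhlin theorem for flows on Kirchberg algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\alpha$ be a flow on a separable simple nuclear C\*-algebra $A$. We prove that $\alpha\otimes\mathrm{id}_{\mathcal O_\infty}$ has the Rokhlin property if and only if $\alpha_t$ is outer for all $t\ne0$ and $A\rtimes_\alpha\mathbb R$ is simple. We then prove that a flow on a Kirchberg algebra has the Rokhlin property if and only if it is outer, equivariantly $\mathcal Z$-stable, and has a purely infinite simple crossed product. Consequently every Kirchberg algebra carries exactly one such flow up to cocycle conjugacy. This is a continuous-time counterpart of Nakamura's Rokhlin theorem for automorphisms. The analogous statement for $\mathbb R^2$ is false.

## 1. Introduction

A noncommutative Rokhlin theorem derives approximately central towers from outerness. Nakamura [N1] proved one for approximately inner automorphisms of a class of Kirchberg algebras (separable, nuclear, simple, purely infinite C\*-algebras). He later extended it to all aperiodic automorphisms of unital Kirchberg algebras [N2]. We treat continuous time.

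A *flow* is a point-norm continuous action $\alpha$ of $\mathbb R$ on a C\*-algebra $A$. It is *outer* if $\alpha_t$ is outer for every $t\ne0$. For separable $A$, put
$$A_\infty=\ell^\infty(A)/c_0(A),\qquad F(A)=(A_\infty\cap A')/\mathrm{Ann}(A).$$
The flow has the *Rokhlin property* [K2, HSWW] if for every $p\in\mathbb R$ there is a unitary $u\in F(A)$ with
$$\alpha_t(u)=e^{ipt}u\qquad(t\in\mathbb R).$$
Smoothing a representing sequence shows that $u$ has an equicontinuous representative. For $\mathcal D=\mathcal O_\infty$ or the Jiang–Su algebra $\mathcal Z$, the flow is *equivariantly $\mathcal D$-stable* if it is cocycle conjugate to $\alpha\otimes\mathrm{id}_{\mathcal D}$.

### Previous results

Gabe and Szabó [GS] classified amenable, isometrically shift-absorbing actions of second countable locally compact groups on Kirchberg algebras. For discrete groups, isometric shift-absorption is equivalent to outerness [IM, GS]. For compact groups, it was characterized by Mukohara and Izumi [Mu, Iz]. For flows, it is equivalent to the Rokhlin property [GS].

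Szabó [Sz] proved Kishimoto's conjecture that every Kirchberg algebra has a unique Rokhlin flow up to cocycle conjugacy. He asked under what assumptions the Rokhlin property of a flow is automatic. It had been verified for special families, notably certain quasi-free flows on Cuntz algebras [K3, BKR]. Kishimoto's general characterizations [K4] involve further asymptotic conditions, such as approximating each $\alpha_t$ by inner automorphisms with almost invariant implementing unitaries.

Recently Houdayer and Marrakchi [HM] proved that an outer flow with full Connes spectrum on the hyperfinite $\mathrm{II}_1$ factor has the von Neumann algebraic Rokhlin property.

### New results

**Theorem A.** *Let $\alpha$ be a flow on a separable simple nuclear C\*-algebra $A$. The following are equivalent.*

1. *$\alpha$ is outer and $A\rtimes_\alpha\mathbb R$ is simple.*
2. *For every flow $\delta$ on a C\*-algebra $D$, every ideal of $(A\otimes D)\rtimes_{\alpha\otimes\delta}\mathbb R$ equals $(A\otimes I)\rtimes\mathbb R$ for a $\delta$-invariant ideal $I$ of $D$.*
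3. *$\alpha\otimes\mathrm{id}_{\mathcal O_\infty}$ has the Rokhlin property.*

**Theorem B.** *Let $\alpha$ be a flow on a Kirchberg algebra $A$. The following are equivalent.*

1. *$\alpha$ has the Rokhlin property.*
2. *$\alpha$ is outer and equivariantly $\mathcal O_\infty$-stable, and $A\rtimes_\alpha\mathbb R$ is simple.*
3. *$\alpha$ is outer and equivariantly $\mathcal Z$-stable, and $A\rtimes_\alpha\mathbb R$ is purely infinite and simple.*

*If $A$ is unital, they are also equivalent to:*

4. *$\alpha$ is outer and equivariantly $\mathcal Z$-stable, $A\rtimes_\alpha\mathbb R$ is simple, and $\alpha$ has no $\beta$-KMS state for any $\beta\in\mathbb R$.*

Together with Szabó's uniqueness theorem, this gives the following.

**Corollary C.** *Up to cocycle conjugacy, every Kirchberg algebra carries exactly one outer, equivariantly $\mathcal Z$-stable flow with purely infinite simple crossed product.*

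No UCT assumption is made. I do not know whether equivariant $\mathcal Z$-stability follows from the other conditions in Theorem B(3).

### Method

The central implication is (1)⇒(2) in Theorem A. It uses the *resonance* phenomenon discovered by Houdayer and Marrakchi [HM, Theorem D]. We need resonance for algebras that need not be factors or have a trace, so Section 3 gives a direct proof.

The main difficulty is that outerness need not survive in weak closures of $A$. Section 4 handles this by studying the stabilizer in $\mathbb R^2$ of a maximal counterexample to (2). Resonance forces the stabilizer to contain a coordinate axis or to be cocompact. Simplicity excludes the first possibility, and outerness excludes the second. Section 5 converts (2) into norm approximations, and Section 6 derives the Rokhlin property.

## 2. Conventions and quoted results

Ideals are closed and two-sided. Inner products are linear in the second variable. The canonical unitaries of a crossed product are $\lambda_t=e^{itH}$, and $\lambda(f)=\int f(t)\lambda_t\,dt$. The dual action is given by $\hat\alpha_p(\lambda_t)=e^{ipt}\lambda_t$.

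The regular representation induced by a representation $\pi$ on $\mathcal H$ acts on $L^2(\mathbb R,\mathcal H)$ by
$$(a\xi)(s)=\pi(\alpha_{-s}(a))\xi(s),\qquad(\lambda_t\xi)(s)=\xi(s-t).$$
There the dual action is implemented by $(\mu_p\xi)(s)=e^{ips}\xi(s)$.

We use standard facts about crossed products and Arveson spectra [P]. Fourier transforms are $\hat\nu(v)=\int e^{i\langle g,v\rangle}d\nu(g)$, and an eigenvector with $\gamma_g(x)=e^{i\langle g,v\rangle}x$ has spectrum $\{v\}$. We also use the following results.

**(Q1)** The dual-invariant ideals of a crossed product $E\rtimes\mathbb R$ are exactly the ideals $I\rtimes\mathbb R$ with $I$ invariant. If $E$ is simple and nuclear, every ideal of $E\otimes D$ has the form $E\otimes I$. Both facts are standard.

**(Q2)** [K1] An automorphism $\vartheta$ of a separable simple C\*-algebra is outer if and only if $\pi\circ\vartheta$ is inequivalent to $\pi$ for some irreducible representation $\pi$.

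**(Q3)** [GS] A flow on a separable unital $\mathcal O_\infty$-absorbing C\*-algebra $A$ has the Rokhlin property if and only if there is a linear map $\mathfrak s:L^2(\mathbb R)\to A_\infty\cap A'$ with $\mathfrak s(\xi)^*\mathfrak s(\eta)=\langle\xi,\eta\rangle1$ and $\alpha_t\circ\mathfrak s=\mathfrak s\circ\lambda_t$.

**(Q4)** [Sz, Theorems A and B] Every Kirchberg algebra has a Rokhlin flow, unique up to cocycle conjugacy.

**(Q5)** [RW, Proposition 5.1] For every $m\geq 2$ there is a contractive order zero map $\psi:M_m\to\mathcal Z$ with $1-\psi(1)\precsim\psi(e_{11})$.

**(Q6)** [R] A separable simple nuclear $\mathcal Z$-stable C\*-algebra is purely infinite if and only if it has no trace. Here traces are nonzero, densely defined and lower semicontinuous.

**(Q7)** [KK; T, Theorem 7.2.14] A flow on a unital C\*-algebra has a KMS state at some real inverse temperature if and only if its crossed product has a trace $\tau$ with $\tau\circ\hat\alpha_p=e^{cp}\tau$ for some $c\in\mathbb R$ and all $p$. A $0$-KMS state means an invariant tracial state.

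## 3. Resonance

Let $\delta$ be a $\sigma$-weakly continuous flow on a von Neumann algebra $L$ with $Z(L)^\delta=\mathbb C$. Let $Q=L\rtimes_\delta\mathbb R$ be the von Neumann crossed product, and put
$$N=L'\cap Q,\qquad\gamma_{(r,p)}=(\operatorname{Ad}\lambda_r\circ\hat\delta_p)|_N.$$
Since $Q^{\hat\delta}=L$, we have $N^\gamma=Z(L)^\delta=\mathbb C$. Let $S\subset\mathbb R^2$ be the Arveson spectrum of $\gamma$. Its points are written $(q,t)$, with pairing $rq+pt$.

**Proposition 3.1.** *For $(q,t),(q',t')\in S$ we have $qt'+q't\in2\pi\mathbb Z$. The closed subgroup $\Lambda$ generated by $S$ is either discrete or a coordinate axis.*

*Proof.* **Step 1: an identity.** Let $x,y\in N$ have compact spectra, and let $\varphi,\psi\in C_c^\infty(\mathbb R)$. Write $\varphi(v)=\int\varphi_0(r)e^{irv}dr$ and $\kappa=\varphi_0\hat\psi$. Put
$$k(p)=\int\varphi(p+u)\psi(u)\,du=\int\kappa(r)e^{irp}\,dr,$$
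$$x_p=\gamma_{(0,p)}(x),\qquad y^{[p]}=\int\kappa(r)e^{irp}\gamma_{(r,0)}(y)\,dr.$$
Thus $y^{[p]}$ is obtained from $y$ by the Fourier multiplier $(q',t')\mapsto k(p+q')$. In particular it vanishes for large $|p|$. We claim that
$$\int k(p)\,y\,x_p\,dp=\int x_p\,y^{[p]}\,dp.\tag{3.1}$$

Since $x$ has compact spectrum, there is a real $\varphi_1\in C_c(\mathbb R)$ such that
$$x_p\varphi(H+v)=\varphi_1(H+v)x_p\varphi(H+v)\qquad(p,v\in\mathbb R).$$
By Cauchy–Schwarz, the integral
$$w_u=\int x_p\,\varphi(H+p+u)\,dp$$
therefore converges weakly and has norm at most $\|x\|\|\varphi\|_2\|\varphi_1\|_2$. It belongs to $Q$ and is fixed by $\hat\delta$. So $w_u\in L$, and hence $yw_u=w_uy$.

Let $\xi$ be a vector with compact $H$-spectrum. Apply $yw_u=w_uy$ to $\psi(H+u)\xi$ and integrate over $u$. The integrands vanish outside a compact set of pairs $(p,u)$, so we may integrate over $u$ first. On the left we use
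$$\int\varphi(H+p+u)\psi(H+u)\xi\,du=k(p)\xi.$$
On the right we use
$$\int\varphi(H+p+u)\,y\,\psi(H+u)\xi\,du
=\int\varphi_0(r)e^{irp}\gamma_{(r,0)}(y)\int e^{ir(H+u)}\psi(H+u)\xi\,du\,dr
=y^{[p]}\xi.$$
Such vectors $\xi$ are dense, which proves (3.1).

**Step 2: the spectral relation.** Suppose two points of $S$ violate the asserted relation. Choose nonzero $\varphi,\psi\ge0$ with sufficiently small supports, and then compact neighbourhoods $V,V'$ of the two points, so that
$$m(q,t,q',t')=\hat k(t)\hat k(t')\bigl(1-e^{-i(tq'+t'q)}\bigr)$$
has no zero on $V\times V'$. Choose nonzero $x,y\in N$ with spectra in the interiors of $V,V'$ respectively. For $g,g'\in\mathbb R^2$ put
$$F(g,g')=\gamma_g(x)\gamma_{g'}(y),\qquad F'(g,g')=\gamma_{g'}(y)\gamma_g(x).$$
Finite measures on $\mathbb R^4$ act on these bounded norm-continuous functions by $(\nu F)(z)=\int F(z+z')\,d\nu(z')$.

Choose $P$ so that $\operatorname{supp}k-q\subset(-P,P)$ whenever $(q,t)\in V\cup V'$. The right side of (3.1) may then be integrated over $[-P,P]$. Applying (3.1) to all translates of $x$ and $y$ gives $\nu_0F'=\nu_1F$, for finite measures whose transforms on $V\times V'$ are
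$$\hat\nu_0=\hat k(t),\qquad\hat\nu_1=\int_{-P}^Pe^{ipt}k(p+q')\,dp=e^{-itq'}\hat k(t).$$
Exchanging the roles of $x$ and $y$ gives $\nu_2F=\nu_3F'$, with $\hat\nu_2=\hat k(t')$ and $\hat\nu_3=e^{-it'q}\hat k(t')$ on $V\times V'$. Thus $\nu=\nu_0*\nu_2-\nu_1*\nu_3$ annihilates $F$, and $\hat\nu=m$ on $V\times V'$.

Choose $f,f'\in L^1(\mathbb R^2)$ whose transforms are supported in $V,V'$ and equal $1$ near the spectra of $x,y$. Then $(f\otimes f')F=F$. By Wiener's lemma, $f\otimes f'\in L^1(\mathbb R^4)*\nu$. Hence $F=0$.

So $x\gamma_g(y)=0$ for all $g$. The join of the range projections of the $\gamma_g(y)$ is nonzero and $\gamma$-invariant, so it is $1$. This forces $x=0$, a contradiction.

**Step 3: the subgroup.** The bilinear form $qt'+q't$ takes values in $2\pi\mathbb Z$ on $\Lambda\times\Lambda$. If $\Lambda$ is not discrete, it contains a line. By continuity, this line is orthogonal to all of $\Lambda$ for the form. In particular it is isotropic, so it is a coordinate axis. Each axis is its own orthogonal complement, so $\Lambda$ equals that axis. ∎

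## 4. Ideals of diagonal crossed products

In this section $A$ is separable, simple, nuclear and unital, $\alpha$ is outer, and $B=A\rtimes_\alpha\mathbb R$ is simple.

For a flow $\delta$ on a unital C\*-algebra $D$, put $C=(A\otimes D)\rtimes\mathbb R$. It contains $D\rtimes\mathbb R$. Define an action $\theta$ of $\mathbb R^2$ on $C$ by
$$\theta_{(r,p)}(a)=\alpha_r(a),\qquad\theta_{(r,p)}(d)=d,\qquad\theta_{(r,p)}(\lambda_s)=e^{ips}\lambda_s\qquad(a\in A,\ d\in D).$$

Call an ideal *induced* if it has the form $(A\otimes I)\rtimes\mathbb R$. Induced ideals are $\theta$-invariant. By (Q1), every ideal invariant under all $\theta_{(0,p)}$ is induced. Call an ideal *small* if it contains no nonzero induced ideal.

**Lemma 4.1.** *An ideal of $C$ invariant under all $\theta_{(r,0)}$ is induced. An ideal $J$ is small if and only if $J\cap(D\rtimes\mathbb R)=0$.*

*Proof.* Form the crossed product of $C$ by $r\mapsto\theta_{(r,0)}$, with canonical unitaries $v_r$. There is an isomorphism
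$$C\rtimes\mathbb R\cong B\otimes(D\rtimes\mathbb R),\qquad v_r\mapsto\lambda_r\otimes1,\quad\lambda_s\mapsto\lambda_s\otimes\lambda_s,$$
which is the identity on $A\otimes D$.

Let $J$ be invariant under all $\theta_{(r,0)}$. By (Q1), the ideal $J\rtimes\mathbb R$ has the form $B\otimes I_0$. It is therefore invariant under $\hat\alpha_p\otimes\mathrm{id}$, which multiplies $v_r$ by $e^{ipr}$ and $\lambda_s$ by $e^{ips}$. It is also invariant under the dual automorphism that fixes $C$ and multiplies $v_r$ by $e^{-ipr}$. Composing the two gives $\theta_{(0,p)}(J)\rtimes\mathbb R=J\rtimes\mathbb R$. Hence $\theta_{(0,p)}(J)=J$ for all $p$, and $J$ is induced.

For any ideal $J$, the intersection $J\cap(D\rtimes\mathbb R)$ lies in $\bigcap_r\theta_{(r,0)}(J)$, which is induced by the first part. So it vanishes if $J$ is small. The converse is clear. ∎

**Theorem 4.2.** *Condition (2) of Theorem A holds.*

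*Proof.* By passing to the unitization we may assume that $D$ is unital. Writing $D$ as the inductive limit of its separable unital invariant subalgebras, we may assume that it is separable.

Suppose some ideal is not induced. Intersections of induced ideals are induced, so some primitive ideal $J_0$ is not induced. After dividing by the largest induced ideal in $J_0$, we may assume that $J_0$ is nonzero and small. Since $J_0$ is prime, any two nonzero induced ideals then have nonzero intersection.

By Lemma 4.1, an ideal is small exactly when the quotient map is isometric on $D\rtimes\mathbb R$. So Zorn's lemma gives a maximal small ideal $J\supset J_0$. Any two ideals strictly containing $J$ contain a common nonzero induced ideal. Hence $J$ is prime, and therefore primitive, because $C$ is separable.

Fix an irreducible representation $\sigma$ of $C$ on $\mathcal H$ with kernel $J$. It is given by commuting representations $\pi$ of $A$ and $\rho$ of $D$, and a unitary group $U$. The representation $\rho$ is faithful.

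Every $\theta_g(J)$ is again a maximal small ideal. Consider the closed subgroup
$$G=\{g\in\mathbb R^2:\theta_g(J)=J\}.$$
Since $J$ is not induced, (Q1) and Lemma 4.1 show that
$$G\text{ contains neither coordinate axis.}\tag{4.1}$$

**Step 1: $G$ is not cocompact.**

Suppose $K=\mathbb R^2/G$ is compact. Write $J_k=\theta_k(J)$ for $k\in K$. For open $V\subset K$ put
$$I_V=\bigcap_{k\notin V}J_k.$$
Then $\theta_g(I_V)=I_{V+g}$. If $V$ and $V'$ are disjoint, then $I_V\cap I_{V'}=\bigcap_kJ_k$. This is an induced ideal contained in $J$, so it is zero.

We claim that $I_V\ne0$ whenever $V\neq\emptyset$. We may assume $0\in V$. For $k\ne0$, maximality gives $J_k\not\subset J$. Choose a positive $c\in J_k$ with $\|c+J\|=1$. The function $k'\mapsto\|c+J_{k'}\|$ is continuous. So $(c-\frac12)_+$ lies in $J_{k'}$ for all $k'$ in a neighbourhood $W_k$ of $k$, and does not lie in $J$. Thus $\bigcap_{k'\in W_k}J_{k'}\not\subset J$. Finitely many $W_k$ cover $K\setminus V$, and $J$ is prime. Hence $I_V\not\subset J$, proving the claim.

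By (4.1) there is a character $\chi$ of $K$ with $\chi(0,p)=e^{ipt}$ for some $t\ne0$. By (Q2), choose an irreducible representation $\pi_1$ of $A$ that is inequivalent to $\pi_1\circ\alpha_t$. Let $\sigma_1$ be the regular representation of $C$ induced by $\pi_1\otimes\rho$. Let $e_V$ be the support projection of $\sigma_1(I_V)$. These projections are central in $\sigma_1(C)''$, and
$$\mu_pe_V\mu_p^*=e_{V+(0,p)},\qquad e_Ve_{V'}=0\ \text{ if }V\cap V'=\emptyset.$$

If $V_1,\dots,V_n$ is an open cover of $K$, then $\bigvee_ie_{V_i}=1$. To see this, choose a nonempty open set $V_0$ each of whose translates lies in some $V_i$. Then $\sum_iI_{V_i}$ contains the ideal generated by all the $I_{V_0+k}$. That ideal is nonzero and $\theta$-invariant, so it equals $(A\otimes I)\rtimes\mathbb R$ with $I\neq0$. The subspace $\overline{\rho(I)\mathcal H}$ is nonzero and $\sigma$-invariant, so it is $\mathcal H$. Therefore $\sigma_1$ is nondegenerate on $(A\otimes I)\rtimes\mathbb R$.

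Now take a finite open cover such that $\chi$ varies by at most $\varepsilon$ on each $V_i$. Choose points $k_i\in V_i$ and central projections $f_i\le e_{V_i}$ with sum $1$. Form the unitary $\sum_i\chi(k_i)f_i$. Two such unitaries, with tolerances $\varepsilon$ and $\varepsilon'$, differ by at most $\varepsilon+\varepsilon'$, because $f_if'_j\neq0$ implies $V_i\cap V'_j\neq\emptyset$. So as $\varepsilon\to0$ they converge to a unitary $z\in\sigma_1(C)'$. Translating the covers gives
$$\mu_pz\mu_p^*=e^{-ipt}z.$$

Thus $z\lambda_t$ commutes with every $\mu_p$, so it is multiplication by a measurable field of unitaries $w(s)$. It implements $\alpha_t$ on $A$. Since $A$ is separable, for almost every $s$ we have
$$w(s)\bigl(\pi_1(\alpha_{-s}(a))\otimes1\bigr)w(s)^*=\pi_1(\alpha_{t-s}(a))\otimes1\qquad(a\in A).$$
This contradicts the choice of $\pi_1$ and completes Step 1.

**Step 2: producing elements of $G$.**

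Put $L=\pi(A)'$, and write $\delta$ also for the flow $\operatorname{Ad}U$ on $L$. Since $\rho(D)\subset L$ and $\sigma$ is irreducible, $Z(L)^\delta=\mathbb C$. Let $Q,N,\gamma,S,\Lambda$ be as in Section 3.

Let $L_c\subset L$ be the $\sigma$-weakly dense C\*-subalgebra of elements with norm-continuous orbits. It contains $\rho(D)$. The natural representation of $(A\otimes L_c)\rtimes\mathbb R$ on $\mathcal H$ is faithful on $L_c$, so its kernel is small. By Lemma 4.1,
$$L_c\rtimes\mathbb R\text{ acts faithfully on }\mathcal H.\tag{4.2}$$

**(a)** *If $\gamma_{(r,0)}=\mathrm{id}$, then $(r,0)\in G$.*

Since $A$ is nuclear, $L$ is injective, and hence so is $Q$. By (4.2), the multiplier algebra $M(L_c\rtimes\mathbb R)$ is a subalgebra of $B(\mathcal H)$. Extend its canonical homomorphism into $Q$ to a unital completely positive map $\Theta:B(\mathcal H)\to Q$. The multiplicative domain of $\Theta$ contains $L_c$ and all $U_s$. It follows that
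$$\Theta(\pi(a))\in N,\qquad\Theta(\pi(\alpha_s(a)))=\gamma_{(s,0)}\bigl(\Theta(\pi(a))\bigr).$$

Put $\Psi=\Theta\circ\sigma$. This map is injective on $D\rtimes\mathbb R$. So the largest ideal of $C$ contained in $\ker\Psi$ is small. That ideal contains $J$, and therefore equals $J$.

The products $ab$ with $a\in A$ and $b\in D\rtimes\mathbb R$ span a dense subspace of $C$, and $\Psi(ab)=\Theta(\pi(a))\Psi(b)$. If $\gamma_{(r,0)}=\mathrm{id}$, we conclude that $\Psi\circ\theta_{(r,0)}=\Psi$. Hence $\theta_{(r,0)}(J)=J$.

**(b)** *If $(q,t)$ is an eigenvalue of $\gamma$, then $(t,-q)\in G$.*

By ergodicity there is a unitary eigenvector $x\in N$. The unitary $w=x\lambda_t^*$ is fixed by $\hat\delta$, so it lies in $L$. It satisfies $\delta_s(w)=e^{isq}w$ and $w\delta_t(d)=dw$ for $d\in L$. On $\mathcal H$, the unitary $wU_t$ therefore commutes with $\rho(D)$, implements $\alpha_t$ on $\pi(A)$, and conjugates $U_s$ to $e^{-isq}U_s$. So $\sigma\circ\theta_{(t,-q)}$ is unitarily equivalent to $\sigma$.

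**(c)** *If $q$ lies in the spectrum of $\delta|_{Z(L)}$, then $(0,q)\in G$.*

Let $Z_n$ be the nonempty set of norm-one elements of $Z(L)$ with spectrum in $[q-\frac1n,q+\frac1n]$. Bernstein's inequality gives $\|\delta_s(z)-e^{iqs}z\|\le|s|/n$ for $z\in Z_n$. Consequently
$$\lim_n\sup_{z\in Z_n}\|\sigma(c)z-z\sigma(\theta_{(0,q)}(c))\|=0\qquad(c\in C).$$
It follows that
$$J'=\Bigl\{c\in C:\lim_n\sup_{z\in Z_n}\|z\sigma(c)\|=0\Bigr\}$$
is an ideal containing both $J$ and $\theta_{(0,q)}(J)$. By maximality of these two ideals, it suffices to show that $J'$ is small.

Let $d\in D$ have norm one. For $z\in Z_n$ and $0<\varepsilon<1$, the translates of the central projection $1_{(1-\varepsilon,1]}(|z|)$ have join $1$. Since $Z_n$ is translation invariant, this gives
$$\sup_{z\in Z_n}\|z\rho(d)\|=1.$$
Choose $s_0>0$ such that every $y=z\rho(d)$ with $z\in Z_1$ satisfies $\|\delta_s(y^*y)-y^*y\|\le\frac14$ for $|s|\le s_0$. Choose $f\in C_c(\mathbb R)$ such that $f*f$ is a unit vector in $L^2(\mathbb R)$ supported in $[-s_0,s_0]$.

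By (4.2), the norm of $z\sigma(d\lambda(f))=yU(f)$ can be computed in the regular representation of $L_c\rtimes\mathbb R$. Testing on vectors $f\otimes\xi$ gives
$$\|yU(f)\|^2\|f\|_2^2\ge\|y\|^2-\tfrac14.$$
Hence $d\lambda(f)\notin J'$. As $d$ was arbitrary, $J'$ is small.

**Step 3: the contradiction.** By Proposition 3.1, one of the following three cases occurs.

*Case 1: $S\subset\{q=0\}$.* Then every $\gamma_{(r,0)}$ is trivial. By (a), $G\supset\mathbb R\times\{0\}$, contrary to (4.1).

*Case 2: $\Lambda=\{t=0\}$.* Then $\hat\delta$ is trivial on $N$, so $N=Z(L)$. By (c), $(0,q)\in G$ whenever $(q,0)\in S$. Since $G$ is a closed subgroup, $G\supset\{0\}\times\mathbb R$, contrary to (4.1).

*Case 3: $\Lambda$ is discrete and some $(q,t)\in S$ has $q\ne0$.* Every point of $S$ is isolated, hence is an eigenvalue. If $S$ spans $\mathbb R^2$, then so does $G$, by (b). Otherwise $\Lambda=\mathbb Z(q_0,t_0)$ with $q_0\ne0$. Then $\gamma_{(2\pi/q_0,0)}$ is trivial, and by (a) and (b), $G$ contains the independent vectors $(2\pi/q_0,0)$ and $(t,-q)$. Either way $G$ is cocompact, contrary to Step 1. ∎

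## 5. From ideals to norm approximations

We keep the assumptions of Section 4.

An *equivariant correspondence* is a right Hilbert $A$-module $\mathcal E$ with a unital left action of $A$ and a strongly continuous one-parameter group $u$ such that
$$u_t(a\zeta b)=\alpha_t(a)u_t(\zeta)\alpha_t(b),\qquad\langle u_t\zeta,u_t\zeta'\rangle=\alpha_t(\langle\zeta,\zeta'\rangle).$$
The *coefficient* of $\zeta\in\mathcal E$ is $\Phi_\zeta(a,t)=\langle\zeta,a\,u_t\zeta\rangle$.

The next proposition says that all nonzero equivariant correspondences have the same approximate coefficients. Correspondences are used in a related way in [HM]. The smoothing in Step 2 follows an idea from the theory of amenable actions [BC, OS].

**Proposition 5.1.** *Let $\mathcal E\ne0$ and $\mathcal F$ be equivariant correspondences, and let $\kappa\in\mathcal F$ satisfy $\langle\kappa,\kappa\rangle=1$. For every compact $\Omega\subset A$ and all $T,\varepsilon>0$, there are $n$ and $\zeta\in\mathcal E^n$ with $\|\zeta\|\le1$ and*
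$$\|\Phi_\zeta(a,t)-\Phi_\kappa(a,t)\|<\varepsilon\qquad(a\in\Omega,\ |t|\le T).$$

*Proof.* Let $\mathcal K$ be the set of coefficients of contractions in the modules $\mathcal E^n$, $n\geq1$. Taking direct sums shows that $\mathcal K$ is convex.

**Step 1.** *For each covariant representation $(\pi,U)$ of $(A,\alpha)$ on a Hilbert space $\mathcal H$, there is a net $\Phi_i\in\mathcal K$ such that, for each $a$, $\pi(\Phi_i(a,t))\to\pi(\Phi_\kappa(a,t))$ in the weak operator topology, locally uniformly in $t$.*

Let $L=\pi(A)'$ with the flow $\delta=\operatorname{Ad}U$, and put $C=(A\otimes L_c)\rtimes\mathbb R$. This algebra acts on $\mathcal E\otimes_\pi\mathcal H$ through $a\otimes1$, $1\otimes d$ and $W_t=u_t\otimes U_t$. It acts in the same way on $\mathcal F\otimes_\pi\mathcal H$. We have
$$\langle\zeta\otimes\xi,\ ad\lambda_t(\zeta\otimes\xi)\rangle=\langle\xi,\pi(\Phi_\zeta(a,t))\,d\,U_t\xi\rangle.\tag{5.1}$$
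Since $A$ is simple, $\mathcal E$ is full, so $L$ acts faithfully on $\mathcal E\otimes_\pi\mathcal H$. By Theorem 4.2, so does $C$.

Fix a unit vector $\xi\in\mathcal H$, and let $\omega$ be the vector state of $\kappa\otimes\xi$. By faithfulness, $\omega$ is a weak\* limit on $C$ of the vector states $\omega_i$ of unit vectors $\eta_i\in\mathcal E^{n_i}\otimes_\pi\mathcal H$. It follows that
$$\omega_i(ad\lambda_t)\to\omega(ad\lambda_t)\quad\text{locally uniformly in }t\qquad(a\in A,\ d\in L_c).\tag{5.2}$$
To see this, take a positive contraction $c\in C$ with $\omega(c)$ close to $1$. Then use Cauchy–Schwarz and the norm continuity of $t\mapsto ad\lambda_tc$.

For $d\in L$ and a probability density $f\in C_c(\mathbb R)$, the element $d_f=\int f(t)\delta_t(d)\,dt$ lies in $L_c$, and
$$|\omega_i(d)-\omega_i(d_f)|\le2\|d\|\sup_{t\in\operatorname{supp}f}\|W_t\eta_i-\eta_i\|.$$
By (5.2), the limit of the right side is small when $f$ is supported near $0$. Thus $\omega_i|_L$ converges weakly in $L_*$ to $\omega|_L=\langle\xi,\cdot\,\xi\rangle$. Passing to convex combinations of tails, we may assume that this convergence is in norm, while retaining (5.2).

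Represent these normal states by vectors $\xi^0,\eta_i^0$ in the natural cone of the standard form of $L$. Then
$$\|\xi^0-\eta^0_i\|^2\le\|(\omega-\omega_i)|_L\|\to0.$$
Compose the $L$-linear partial isometries determined by $\xi\mapsto\xi^0$ and $\eta_i^0\mapsto\eta_i$. This gives $L$-linear contractions
$$T_i:\mathcal H\to\mathcal E^{n_i}\otimes_\pi\mathcal H,\qquad\|T_i\xi-\eta_i\|\to0.$$

The linking algebra of $\mathcal E^{n_i}$ acts on $(\mathcal E^{n_i}\oplus A)\otimes_\pi\mathcal H$ with commutant $1\otimes L$. By Kaplansky's density theorem, $T_i$ is therefore a strong limit of maps $\xi'\mapsto\zeta\otimes\xi'$ with $\|\zeta\|\le1$. So, after reindexing, we may replace $\eta_i$ in (5.2) by $\zeta_i\otimes\xi$ with $\|\zeta_i\|\le1$.

Apply this to finite multiples of $(\pi,U)$, taking matrix units for $d$ in (5.1). We obtain a net $\Phi_i=\Phi_{\zeta_i}$ with $\pi(\Phi_i(a,t))U_t\to\pi(\Phi_\kappa(a,t))U_t$ weakly, locally uniformly in $t$. The factor $U_t$ can be removed, because the net is bounded and each set $\{U_{-t}\xi':|t|\le T\}$ is compact.

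**Step 2.** Apply Step 1 to the regular representation induced by the universal representation of $A$. For $\omega\in A^*$ and $f_1\in L^1(\mathbb R)$, the functional $\int f_1(s)\,\omega\circ\alpha_s\,ds$ is a matrix coefficient of this representation. Hence
$$\int f_1(s)\,\omega\bigl(\alpha_s(\Phi_{\zeta_i}(a,t)-\Phi_\kappa(a,t))\bigr)\,ds\to0\tag{5.3}$$
locally uniformly in $t$.

Fix a probability density $f\in C_c(\mathbb R)$, and write $\zeta'=\int f(s)u_s\zeta\,ds$. Then
$$\Phi_{\zeta'}(a,t)=\iint f(s)f(s+r)\,\alpha_s\bigl(\Phi_\zeta(\alpha_{-s}(a),t+r)\bigr)\,ds\,dr.$$
The function $(s,r)\mapsto f(s)f(s+r)\alpha_{-s}(a)$ is an $L^1$-limit of finite sums of functions $f_1(s)f_2(r)b$, with $f_1,f_2\in C_c(\mathbb R)$ and $b\in A$. So (5.3) shows that $\Phi_{\zeta_i'}(a,t)\to\Phi_{\kappa'}(a,t)$ in the weak topology of $A$, for every $(a,t)$.

The functions $\Phi_{\zeta_i'}$ lie in $\mathcal K$ and are equicontinuous on $\Omega\times[-T,T]$. Apply Mazur's theorem at a sufficiently fine finite set of points $(a,t)$. It shows that convex combinations of these functions approximate $\Phi_{\kappa'}$ in norm, uniformly on $\Omega\times[-T,T]$. Finally, $\kappa'\to\kappa$ as the support of $f$ shrinks to $0$. ∎

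## 6. Proofs of the main theorems

Fix a Gaussian unit vector $k\in L^2(\mathbb R)$ and put $c(t)=\langle k,\lambda_tk\rangle$. The translates of $k$ span a dense subspace. The module $L^2(\mathbb R)\otimes A$, with left multiplication on $A$ and the group $\lambda_t\otimes\alpha_t$, is an equivariant correspondence, and
$$\Phi_{k\otimes1}(a,t)=c(t)a.\tag{6.1}$$
We also write $\alpha$ for $\alpha\otimes\mathrm{id}$ and for the entrywise action on matrices.

### 6.1. Two reductions

**Lemma 6.1.** *Let $A$ be separable and unital, let $\mathcal D\in\{\mathcal O_\infty,\mathcal Z\}$, and suppose $A\otimes\mathcal D$ absorbs $\mathcal O_\infty$. Suppose that for every finite $\Omega\subset A$ and all $T,\varepsilon>0$ there is $s\in A\otimes\mathcal D$ with*
$$\|s^*(a\otimes1)\alpha_t(s)-c(t)\,a\otimes1\|<\varepsilon\qquad(a\in\Omega,\ |t|\le T).\tag{6.2}$$
*Then $\alpha\otimes\mathrm{id}_{\mathcal D}$ has the Rokhlin property.*

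*Proof.* There is an approximately central sequence of unital embeddings $\mathcal D\to\mathcal D$. Applying one of them to the second tensor factor preserves (6.2) and makes $s$ almost commute with any given finite subset of $1\otimes\mathcal D$. So there is $s\in(A\otimes\mathcal D)_\infty$ with
$$s^*x\alpha_t(s)=c(t)x\qquad(x\in A\otimes\mathcal D,\ t\in\mathbb R).$$
Taking $t=0$ gives $(xs-sx)^*(xs-sx)=0$, so $s$ commutes with $A\otimes\mathcal D$. Taking $x=1$ gives $\alpha_t(s)^*\alpha_{t'}(s)=\langle\lambda_tk,\lambda_{t'}k\rangle1$. Hence $\lambda_tk\mapsto\alpha_t(s)$ extends to a map as in (Q3). ∎

**Passing to a unital corner.** Let $\alpha$ be a flow on a Kirchberg algebra $A$. The domain of its generator contains a nonzero projection $e$. After perturbing the generator by a bounded inner derivation, we may assume that $e$ is invariant. This cocycle perturbation changes none of the properties under consideration.

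The crossed product $eAe\rtimes\mathbb R$ is a full corner of $A\rtimes\mathbb R$, so it inherits simplicity and pure infiniteness. Outerness passes to $eAe$ by (Q2). Finally, multiplication by $e\otimes1$ is an isomorphism
$$F(A\otimes\mathcal D)\to F(eAe\otimes\mathcal D),$$
by invariance of the central sequence algebra under passage to full corners [Kir, §1]. This isomorphism is equivariant. So the Rokhlin property on $eAe\otimes\mathcal D$ implies the Rokhlin property on $A\otimes\mathcal D$.

### 6.2. Proof of Theorem A

**(1)⇒(3).** First let $A$ be unital. Apply Proposition 5.1 to $\mathcal E=A$ and the coefficient (6.1). It gives $v_1,\dots,v_n\in A$ with
$$\Bigl\|\sum_iv_i^*a\alpha_t(v_i)-c(t)a\Bigr\|<\varepsilon\qquad(a\in\Omega,\ |t|\le T).$$
Let $S_1,\dots,S_n\in\mathcal O_\infty$ be isometries with orthogonal ranges. Then $s=\sum_iv_i\otimes S_i$ satisfies (6.2), and Lemma 6.1 applies.

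In general, $A\otimes\mathcal O_\infty$ is a Kirchberg algebra, and $\alpha\otimes\mathrm{id}$ satisfies (1) by (Q1) and (Q2). Apply the unital case to a corner, and use $\mathcal O_\infty\otimes\mathcal O_\infty\cong\mathcal O_\infty$.

**(3)⇒(2).** Put $C=(A\otimes D)\rtimes\mathbb R$. Let $(u_n)$ represent a Rokhlin unitary of frequency $p$ for $\alpha\otimes\mathrm{id}_{\mathcal O_\infty}$. By dominated convergence on compactly supported functions, the maps $x\mapsto u_n^*xu_n$ converge pointwise on $C\otimes\mathcal O_\infty$ to the dual automorphism at $p$. So $J\otimes\mathcal O_\infty$, and hence $J$, is dual-invariant for every ideal $J$ of $C$. Now apply (Q1).

**(2)⇒(1).** Taking $D=\mathbb C$ shows that $A\rtimes\mathbb R$ is simple. For $t\ne0$, take $D=C(\mathbb R/t\mathbb Z)$ with the translation flow. Then $(A\otimes D)\rtimes\mathbb R$ is simple. By Green's imprimitivity theorem it is Morita equivalent to $A\rtimes_{\alpha_t}\mathbb Z$. If $\alpha_t$ were inner, the latter would be $A\otimes C(\mathbb T)$, which is not simple. ∎

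### 6.3. Replacing $\mathcal O_\infty$ by $\mathcal Z$

The isometries $S_i$ are not available in $\mathcal Z$. Pure infiniteness of the crossed product supplies a substitute: almost invariant isometric matrices with many more columns than rows.

**Lemma 6.2.** *Let $A$ be unital and let $B=A\rtimes_\alpha\mathbb R$ be purely infinite and simple. For $R\in\mathbb N$ and $T,\varepsilon>0$, there are positive integers $m,K$ with $K\ge Rm$, and $X\in M_{m,K}(A)$, such that*
$$\|X^*X-1_K\|<\varepsilon,\qquad\|\alpha_t(X)-X\|<\varepsilon\quad(|t|\le T).$$

*Proof.* Let $B$ act on the Hilbert module $L^2(\mathbb R)\otimes A$ by the regular representation. Conjugation by $1\otimes\alpha_t$ fixes $B(L^2(\mathbb R))\otimes1$, acts entrywise on matrices over $A$, and agrees with $\operatorname{Ad}\lambda_t$ on $B$.

Let $P_\ell$ be the projection of $L^2(\mathbb R)$ onto the functions that are constant on each interval $[j\ell,(j+1)\ell)$. Direct computation gives
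$$\|(\lambda_t-1)P_\ell\|\le2\sqrt{|t|/\ell},\qquad\|(1-P_1)\xi\|^2\le\tfrac12\int_{-1}^1\|\lambda_t\xi-\xi\|^2\,dt.\tag{6.3}$$

Fix $0<\eta<1$. Choose a continuous function $g:\mathbb R\to[0,1]$ supported in $[-\eta,\eta]$ with $g(0)=1$. Put $e=g(H)\in B$. By the first estimate in (6.3), there is an integer $\ell$ with $\|(1-e^2)P_\ell\|<\eta$.

Put $M=2R\ell$. Since $e^2$ is properly infinite, there is a row $b=(b_1,\dots,b_M)$ over $\overline{eBe}$ with
$$\|b^*b-e^2\otimes1_M\|<\eta.$$
Then $\|b\|\le2$. Each $b_i$ is supported on both sides by $1_{[-\eta,\eta]}(H)$. Together with (6.3), this gives
$$\|\lambda_tb\lambda_t^*-b\|\le4|t|\eta,\qquad\|(1-P_1)b\|\le2\eta.$$
Approximate $b$ within $\eta$ by a row over $C_c(\mathbb R,A)$ supported in $[-r,r]$, with $r\in\mathbb N$. Fix an integer $n\ge2r$.

Let $E$ be the subprojection of $P_\ell$ corresponding to functions supported in $[0,n\ell]$. Let $E'$ be the subprojection of $P_1$ corresponding to functions supported in $[-r,n\ell+r]$. Their ranks are $n$ and $m=n\ell+2r$, and
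$$\|(1-E')\,b\,(E\otimes1_M)\|\le3\eta.$$
Regard $X=E'b(E\otimes1_M)$ as an element of $M_{m,K}(A)$, where $K=nM\ge Rm$. The estimates above give
$$\|X^*X-1_K\|\le9\eta^2+2\eta,\qquad\|\alpha_t(X)-X\|\le4|t|\eta.$$
Take $\eta$ sufficiently small. ∎

**Proposition 6.3.** *Let $\alpha$ be an outer flow on a Kirchberg algebra $A$ with purely infinite simple crossed product. Then $\alpha\otimes\mathrm{id}_{\mathcal Z}$ has the Rokhlin property.*

*Proof.* By passing to a corner, we may assume that $A$ is unital. Fix $\Omega,T,\varepsilon$ as in Lemma 6.1. All estimates below are for $a\in\Omega$ and $|t|\le T$.

Choose an $\alpha$-invariant state $\phi$, with covariant GNS data $(\pi_\phi,U^\phi,\mathcal H_\phi,\xi_\phi)$. Let $\mathcal E_\phi=\mathcal H_\phi\otimes A$, with left action $\pi_\phi\otimes1$ and group $U^\phi_t\otimes\alpha_t$.

Apply Proposition 5.1 to $\mathcal E_\phi$ and the coefficient (6.1). Approximate the components of the resulting vector by finite sums $\sum_i\pi_\phi(a_{li})\xi_\phi\otimes b_{li}$, for $l=1,\dots,n_1$. This gives
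$$\Bigl\|\sum_{l,i,j}\phi\bigl(a_{li}^*a\alpha_t(a_{lj})\bigr)\,b_{li}^*\alpha_t(b_{lj})-c(t)a\Bigr\|<\varepsilon/2.\tag{6.4}$$
Let $\Omega'$ be the compact set of all the elements $a_{li}^*a\alpha_t(a_{lj})$, and let $\eta>0$.

Apply Proposition 5.1 again, now to $\mathcal E=A$ and $\kappa=\xi_\phi\otimes1\in\mathcal E_\phi$. We get $v_1,\dots,v_{n_2}\in A$ with
$$\Bigl\|\sum_hv_h^*x\alpha_t(v_h)-\phi(x)1\Bigr\|<\eta\qquad(x\in\Omega').$$

Take $X\in M_{m,K}(A)$ from Lemma 6.2 with $K>n_1n_2m$. Stack the blocks $v_hX$ to form $Y\in M_{n_2m,K}(A)$. If the tolerance in Lemma 6.2 is small enough, then
$$\|Y^*x\alpha_t(Y)-\phi(x)1_K\|<2\eta\qquad(x\in\Omega').$$
Stack the blocks $\sum_ia_{li}Yb_{li}$, for $l=1,\dots,n_1$, to form $V\in M_{m',K}(A)$, where $m'=n_1n_2m<K$. The elements $a_{li},b_{li}$ were fixed before $\eta$. So for small $\eta$, (6.4) yields
$$\|V^*a\alpha_t(V)-c(t)\,a1_K\|<\varepsilon.\tag{6.5}$$

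Take $\psi:M_{m'}\to\mathcal Z$ as in (Q5). Put $f=\psi(e_{11})$ and $r_i=\psi^{1/2}(e_{i1})$, so that $r_i^*r_j=\delta_{ij}f$. Since
$$1\precsim\psi(1)\oplus(1-\psi(1))\precsim f\otimes1_{m'+1},$$
there are $z_1,\dots,z_K\in\mathcal Z$ with $\sum_jz_j^*fz_j=1$. Define
$$s=\sum_{i,j}V_{ij}\otimes r_iz_j\in A\otimes\mathcal Z.$$
Then $s^*(a\otimes1)\alpha_t(s)$ is the image of $V^*a\alpha_t(V)$ under the unital completely positive map
$$M_K(A)\to A\otimes\mathcal Z,\qquad(x_{jl})\mapsto\sum_{j,l}x_{jl}\otimes z_j^*fz_l.$$
This map sends $a1_K$ to $a\otimes1$. So (6.5) implies (6.2), and Lemma 6.1 finishes the proof. ∎

### 6.4. Proof of Theorem B and Corollary C

**(1)⇒(2).** Both $\alpha$ and $\alpha\otimes\mathrm{id}_{\mathcal O_\infty}$ are Rokhlin flows on $A\cong A\otimes\mathcal O_\infty$. They are cocycle conjugate by (Q4). Theorem A gives the other two assertions.

**(2)⇒(3).** We have $\mathcal O_\infty\cong\mathcal O_\infty\otimes\mathcal Z$. The crossed product is simple and absorbs $\mathcal O_\infty$, so it is purely infinite.

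**(3)⇒(1).** This is Proposition 6.3, since the Rokhlin property is invariant under cocycle conjugacy.

**(3)⇔(4), for unital $A$.** In both cases $B=A\rtimes\mathbb R$ is separable, simple, nuclear and $\mathcal Z$-stable. By (Q6) and (Q7), it suffices to show that if $B$ has a trace, then it has one scaled by $\hat\alpha$.

Since $B$ is simple, its cone of traces has a compact convex base, obtained by normalizing at a nonzero positive element of the Pedersen ideal. By the Schauder–Tychonoff theorem, each $\hat\alpha_{2^{-n}}$ fixes a ray. These sets of fixed rays are compact and decrease with $n$. So there are a trace $\tau$ and $c\in\mathbb R$ with $\tau\circ\hat\alpha_p=e^{cp}\tau$ for all dyadic $p$. Lower semicontinuity gives $\tau\circ\hat\alpha_p\le e^{cp}\tau$ for all real $p$. Applying this also to $-p$ gives equality.

This proves Theorem B. Corollary C follows from it and (Q4). ∎

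## 7. Sharpness

**Outerness cannot be omitted.** The following flow is of the kind studied by Kawahigashi [Ka]. On the irrational rotation algebra $A_\vartheta=C^*(u,v)$, put
$$\alpha_t(u)=e^{2\pi it}u,\qquad\alpha_t(v)=e^{2\pi i\vartheta t}v.$$
Then $\alpha_1$ is inner. The crossed product is a twisted crossed product of $C_0(\mathbb R)$ by a free minimal translation action of $\mathbb Z^2$, so it is simple. Thus $\alpha\otimes\mathrm{id}_{\mathcal O_\infty}$ satisfies every condition in Theorem B(3) except outerness.

**Theorem B fails for $\mathbb R^2$.** Let $Y$ be a compact metrizable space with a free minimal flow that has a mixing invariant probability measure. The horocycle flow of a compact hyperbolic surface is an example. Put $E=C(Y)\rtimes\mathbb R$, which is simple and nuclear, and let $\epsilon$ be its dual flow. Let $\beta$ be a Rokhlin flow on $\mathcal O_\infty$. On the Kirchberg algebra $E\otimes\mathcal O_\infty$ define
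$$\alpha_{(p,s)}=(\epsilon_p\circ\operatorname{Ad}\lambda_s)\otimes\beta_s.$$
This action is equivariantly $\mathcal O_\infty$-stable because $\beta$ is.

It is also outer. For $s\ne0$ this follows from outerness of $\beta_s$ and (Q2). For $s=0$ it suffices to show that $\epsilon_p$ is outer when $p\ne0$. An implementing unitary would lie in the maximal abelian subalgebra $L^\infty(Y)$ of $L^\infty(Y)\rtimes\mathbb R$. It would be a nonconstant eigenfunction, contrary to mixing.

By Takai duality, the crossed product by the first copy of $\mathbb R$ is $C(Y)\otimes\mathbb K\otimes\mathcal O_\infty$. The crossed product by $\mathbb R^2$ is therefore the stabilization of the diagonal crossed product $(C(Y)\otimes\mathcal O_\infty)\rtimes\mathbb R$. This is simple by Theorem A applied to $\beta$. It absorbs $\mathcal O_\infty$, so it is purely infinite.

If $\alpha$ had unitary eigenvectors in $F(E\otimes\mathcal O_\infty)$ for all characters of $\mathbb R^2$, its restriction to the first copy of $\mathbb R$ would be a Rokhlin flow. This is impossible, because that restriction has a nonsimple crossed product.
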